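\documentclass[a4paper,12pt,oneside]{amsart}

\usepackage{amsmath,amsfonts,amssymb}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Zp}{{\mathbb{Z}_p}}
\newcommand{\Qp}{{\mathbb{Q}_p}}
\newcommand{\Zpn}{{\mathbb{Z}_p^{\mathbb{N}}}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\ol}{\mathcal{O}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\m}{\mathfrak{m}}
\renewcommand{\L}{\Lambda}
\newcommand{\G}{\Gamma}
\newcommand{\wt}{\widetilde}
\newcommand{\ri}{\rightarrow}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Fitt}{Fitt}
\DeclareMathOperator{\Char}{Char}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Coker}{Coker}
\DeclareMathOperator{\Sha}{Sha}
\DeclareMathOperator{\Reg}{Reg}
\DeclareMathOperator{\vol}{vol}
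\DeclareMathOperator{\Tr}{Tr}
\newtheorem{defin}{Definition}[section]
\newtheorem{prop}[defin]{Proposition}
\newtheorem{lemma}[defin]{Lemma}
\newtheorem{cor}[defin]{Corollary}
\newtheorem{rem}[defin]{Remark}
\newtheorem{thm}[defin]{Theorem}

\begin{document}

\title[The Heegner point main conjecture]{The Heegner point main conjecture for elliptic curves over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E$ be an elliptic curve over a global field $F$ of characteristic $p>0$, $K/F$ a quadratic extension satisfying a Heegner hypothesis and $\p$ a place of good ordinary reduction. The ring class fields of $K$ of $\p$-power conductor contain a $\Zpn$-extension. For the $\Z_p^d$-extensions inside it we prove the analogue of Perrin-Riou's Heegner point main conjecture: up to an explicit constant, the characteristic ideal of the torsion of the Selmer dual is the square of the index of the Heegner class. The equality is integral and there is no restriction on $p$. In place of Kolyvagin's argument we use a rigidity property of the Selmer classes which deform in every direction of the tower.
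\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation} When the root number of an elliptic curve is $-1$ throughout an anticyclotomic tower, the Selmer group is not cotorsion, the $p$-adic $L$-function vanishes and Iwasawa's Main Conjecture reads $0=0$. Perrin-Riou \cite{PR} proposed a substitute: the Selmer dual should have rank one, and its torsion should be measured by the square of the index of a class built from Heegner points. Over number fields one divisibility comes from Kolyvagin's method (\cite{Be}, \cite{Ho}), and the equality is now known in many cases (\cite{Wa}, \cite{BCK}; see \cite{CS} for an equivariant version). In this paper we prove the conjecture over global function fields.

Throughout, $F$ is a global field of characteristic $p>0$, $K/F$ is a separable quadratic extension, $E/F$ is an elliptic curve and $\p$ is a place of $F$ of good ordinary reduction. Let $\Sigma$ be the set of places of bad reduction which do not split in $K$. We assume the following Heegner hypothesis.
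\begin{itemize}
\item[{\bf (H)}] The set $\Sigma$ has odd cardinality and $E/K$ has split multiplicative reduction above each place in $\Sigma$. At one such place $\infty$ the reduction is split multiplicative already over $F$.
\end{itemize}
In particular $E$ is non-isotrivial. The classical case of Drinfeld modular curves is $\Sigma=\{\infty\}$.

\subsection{State of the art}

\subsubsection{The extensions} For $l\neq p$ the only $\Z_l$-extension of $K$ is the constant one, so anticyclotomic Iwasawa theory exists only at the characteristic. There, on the other hand, it has infinitely many variables: the ring class fields of $\p$-power conductor contain an extension $\K/K$ with group $\G\simeq\Zpn$. We call $L\subset\K$ a \emph{$\Zp$-finite extension} if $\Gal(L/K)\simeq\Z_p^d$ for some $d\ge1$. We write $\L_L$ for its Iwasawa algebra and $X_L$ for the Pontrjagin dual of the $p$-primary Selmer group of $E/L$.

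Control theorems for $\Z_p^d$-extensions of function fields were proved by Bandini and Longhi \cite{BL} and by Tan \cite{Ta}; by the latter, $X_L$ is finitely generated over $\L_L$. Tan, Trihan and Tsoi \cite{TTT} have recently proved the usual Main Conjecture for semistable curves, under a hypothesis on $\mu$-invariants. In our towers both of its sides are zero, as in the example of \cite{LLTT}.

\subsubsection{The Heegner class} Heegner points define an element $\kappa_L$ in the inverse limit $\cS_L$ of the compact Selmer groups of the layers of $L$. Their heights are given by Qiu's Gross--Zagier formula \cite{Qi}. For $p$ odd and $\Sigma=\{\infty\}$, Breuer (\cite{Br1}, \cite{Br2}) proved that they generate a group of infinite rank over $\K$. Kolyvagin's method has been carried over to function fields for primes $l\neq p$ (\cite{Bro}, \cite{Vi}). It does not apply to $p$, because the cyclic ring class extension attached to an inert place $v$ has degree dividing $|v|+1$. To our knowledge, neither divisibility of Perrin-Riou's conjecture has been established in characteristic $p$.

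\subsection{The present work} The class $\kappa_L$ can be viewed as a homomorphism $X_L\ri\L_L$, so $\kappa_L(X_L)$ is an ideal. In Definition \ref{DefConst} we introduce a rational number $c(L)\neq0$. It is the product of the constant in the Gross--Zagier formula, of a power of $p$ which plays the role of the period, and of the Tamagawa numbers at the places splitting completely in $L$.

\begin{thm}\label{ThmIntr}
Assume {\bf (H)} and let $L\subset\K$ be a $\Zp$-finite extension.
\begin{itemize}
\item[{\bf 1.}] There is a $\Zp$-finite extension $L_0$ such that $\kappa_L\neq0$ whenever $L\supset L_0$.
\item[{\bf 2.}] If $\kappa_L\neq0$, then $X_L$ and $\cS_L$ have rank one over $\L_L$ and
\[ \Char_{\L_L}(\cS_L/\L_L\kappa_L)^2=c(L)\cdot\Char_{\L_L}\big((X_L)_{tor}\big)\ .\]
\item[{\bf 3.}] In all cases $\kappa_L(X_L)^2$ and the first Fitting ideal $\Fitt_1(X_L)$ generate the same ideal of $\L_L[1/p]$.
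\end{itemize}
\end{thm}

Part {\bf 1} is essentially Breuer's theorem in the cases he considers, but our proof is different. Part {\bf 2} is the main conjecture. Part {\bf 3} refines it away from $p$, since it also sees primes of height greater than one. For example it has the following consequence.

\begin{cor}\label{CorIntr}
Let $\chi:\Gal(L/K)\ri\overline{\Q}_p^{\,*}$ be a continuous character and $r$ the dimension of $X_L\otimes_\chi\overline{\Q}_p$. Every element of $\kappa_L(X_L)$ vanishes at $\chi$ to order at least $(r-1)/2$, and the specialization of $\kappa_L$ at $\chi$ is nonzero if and only if $r=1$.
\end{cor}

\begin{rem}
\emph{The primes $p=2,3$ are allowed, $E$ need not be semistable, $\p$ may be anomalous or ramified in $K$, and nothing is assumed on $\mu$-invariants or Tate--Shafarevich groups. We do not treat towers ramified above more than one place of $F$.}
\end{rem}

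The main point of the proof is that norm compatibility in infinitely many directions, at the single place $\p$, is as strong as an Euler system. A specialization of $\kappa_L$ deforms along every direction of $\G$, so all its anticyclotomic $p$-adic heights vanish. This is an identity between local heights above $\p$. In characteristic $p$ these local heights are Serre--Tate parameters and are defined over the separable closure of the global field. Hence we can apply the global Galois group to the identity, and this forces the Selmer group to have dimension one. One divisibility follows. As in classical Iwasawa theory, a class number formula then gives the equality: here it is the Birch and Swinnerton-Dyer formula, proved by Kato and Trihan \cite{KT} in the case we need.

\subsection{Structure of the paper} Section \ref{SelGr} introduces the Selmer groups and the Heegner class. In section \ref{Control} we prove a control theorem with $p$-adic coefficients and use it to compute $\Fitt_1(X_L)$. Section \ref{Univ} contains the rigidity result (Theorem \ref{Rigid}). Theorem \ref{ThmIntr} is proved in section \ref{MC}.

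\section{Selmer groups and Heegner points}\label{SelGr}

\subsection{Notations}

\subsubsection{Fields} For a field $k$ we write $k^s$ for a separable closure and $G_k:=\Gal(k^s/k)$. We fix $\tau\in G_F-G_K$ and embeddings of $\overline{\Q}$ in $\mathbb{C}$ and in $\overline{\Q}_p$. The constant field of $K$ has $q$ elements, $g_K$ is the genus of $K$ and $|v|$ is the order of the residue field at $v$.

Let $\ol_0$ be the maximal order of $K_\p:=K\otimes F_\p$ and $\ol_m:=\ol_{F_\p}+\p^m\ol_0$. The ring class field $K[m]$ is the abelian extension of $K$ corresponding to
\[ K^*\,\A_F^*\,\ol_m^*\prod_{v\in\Sigma}K_v^*\prod_{v\notin\Sigma\cup\{\p\}}\ol_{K_v}^*\ \subset\ \A_K^*\ .\]
The reciprocity map $\ol_0^*/\ol_{F_\p}^*\ri\Gal(\bigcup K[m]/K)$ has open image. Its kernel comes from elements $x\in K^*$ with $x/x^\tau$ constant, so it is finite of order prime to $p$. Hence $\Gal(K[m+1]/K[m])\simeq\ol_m^*/\ol_{m+1}^*$ has order $|\p|$ for $m\ge1$. The pro-$p$ group $\ol_1^*/\ol_{F_\p}^*$ is torsion free, because $K/F$ is separable. So the quotient of $\Gal(\bigcup K[m]/K)$ by its finite torsion subgroup is a group $\G\simeq\Zpn$, and $\K$ is the corresponding field.

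Note that $\tau$ acts on $\G$ by inversion. The inertia groups above $\p$ are open in $\G$, and a place $v\neq\p$ which does not split in $K$ splits completely in $\K/K$.

We also need the constant $\Zp$-extension $K^{ar}/K$. We put $\wt\G:=\Gal(\K K^{ar}/K)$ and let $\deg:\wt\G\ri\Gal(K^{ar}/K)=\Zp$ be the projection.

\subsubsection{Elliptic curves}\label{EllCur} Let $\rho:G_F\ri\Z_p^*$ be the character giving the action on the \'etale quotient of $E[p^\infty]$. It is unramified at $\p$ and sends Frobenius to the unit root $\alpha$ of $X^2-a_\p X+|\p|$, which is not a root of unity. The minimal discriminant of $E/K$ is $\Delta$ and its Tamagawa numbers are $c_v$.

We write $L(\chi,s)$ for the $L$-function of $E/K$ twisted by a character $\chi$ of finite order, and $\langle\ ,\ \rangle_k$ for the N\'eron--Tate pairing relative to a finite extension $k/K$. Heights and derivatives $L'(\chi,1)$ are always divided by $\log q$, so that they are algebraic numbers.

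If $k\supset F$ and $E(k^s)$ has a point of order $p$, then $j(E)\in k^p$. If $j(E)\in F^p$, then $E$ is the Frobenius twist of a curve over $F$. Thus $E$ is always isogenous over $F$ to a curve with $j\notin F^p$.

\subsubsection{Duals and ideals} The Pontrjagin dual of $N$ is $N^\vee$, and $\iota$ is the involution $\gamma\mapsto\gamma^{-1}$ of an Iwasawa algebra. For a module with $r$ generators, $\Fitt_1$ is the ideal generated by the minors of size $r-1$ of a matrix of relations. It commutes with base change. For a module of rank one over a noetherian factorial ring, its greatest common divisor generates the characteristic ideal of the torsion submodule. The use of Fitting ideals to pass between $\Zp$-finite extensions goes back to \cite{BL}.

\subsection{The Selmer groups} All cohomology is flat cohomology. For $k/K$ finite put
\[ \Sel_E(k):=\Ker\Big\{H^1(k,E[p^\infty])\ri\prod_wH^1(k_w,E)\Big\}\ ,\]
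and take direct limits for infinite extensions. If $L\subset\K K^{ar}$ and $\Gal(L/K)$ is topologically finitely generated, then $X_L:=\Sel_E(L)^\vee$ is finitely generated over $\L_L:=\Zp[[\Gal(L/K)]]$ by \cite[Theorem 1.3]{Ta}. If $L\subset\K$, then $\tau$ gives an isomorphism $X_L\simeq X_L^\iota$.

\begin{lemma}\label{IntControl}
Let $L$ be $\Zp$-finite and $k/K$ a finite subextension. The map $\Sel_E(k)\ri\Sel_E(L)^{\Gal(L/k)}$ has finite kernel and cokernel. The order of the kernel is bounded independently of $k$. The order of the cokernel is bounded in terms of the number of places of $k$ which lie above $\p$, or are bad and do not split completely in $L$.
\end{lemma}

\noindent\emph{Proof.} The group $E(L)[p^\infty]$ is finite and $H^i(\Gal(L/k),E(L)[p^\infty])$ has bounded order for $i=1,2$, by \cite[Lemmas 4.1 and 4.3]{BL}. By the snake lemma it remains to bound the groups $H^1(\Gal(L_w/k_w),E(L_w))$. Such a group is zero if $w$ splits completely. If $w\nmid\p$, its order is at most the number of components of the special fibre (\cite[I.3.8]{Mi2}). If $w\mid\p$ has residue field $\mathbb{F}_w$, its order is at most $|E(\mathbb{F}_w)|^{d+1}$ (\cite[Theorem 1.1]{Ta}), and the residue fields of $\K$ above $\p$ are finite.$\qquad\square$

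\medskip
Let $\cS_L:=\varprojlim_kT_p\Sel_E(k)$, the limit being taken under corestriction. By the lemma, $T_p\Sel_E(k)$ embeds with bounded index in
\[ \Hom_\Zp\big(X_L\otimes_{\L_L}\Zp[\Gal(k/K)],\Zp\big)=\Hom_{\L_L}\big(X_L,\Zp[\Gal(k/K)]\big)\ .\]
In the limit we get an $\iota$-semilinear injection with finite cokernel
\begin{equation}\label{SHom} \cS_L\hookrightarrow\Hom_{\L_L}(X_L,\L_L)\ ,\end{equation}
which is compatible with change of $L$.

\subsection{The Heegner points} We use the setting of \cite[Section 1.2]{Qi}. Let $\mathbb{B}$ be the incoherent quaternion algebra over $\A_F$ ramified at $\Sigma$, $\mathcal{M}$ the associated tower of modular curves and $\pi=\otimes\pi_v$ the representation of $\mathbb{B}^*$ on the modular parametrizations of $E$. Fix an embedding $\A_K\hookrightarrow\mathbb{B}$ and a point $P_0$ of $\mathcal{M}$ fixed by $K^*$.

For $v\in\Sigma$, the representation $\pi_v$ has dimension one and $K_v^*$ acts trivially on it, by {\bf (H)}. We choose $\phi=\otimes\phi_v\neq0$ in $\pi$ so that, for $v\notin\Sigma$, $\phi_v$ is the new vector for an Eichler order containing $\ol_{K_v}$. We scale $\phi$ so that it is a morphism to $E$ from the quotient of $\mathcal{M}$ by the stabilizer of $\phi$.

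The lattices $\ol_m\subset K_\p$ define a ray $x_0,x_1,\dots$ in the tree of $\mathbb{B}_\p^*$, starting at the vertex attached to $\phi_\p$. Choose $\eta_m\in\mathbb{B}_\p^*$ with $\eta_mx_0=x_m$ and put $y_m:=(\eta_m\phi)(P_0)\in E(K[m])$. For $m\ge1$ the neighbours of $x_m$ are $x_{m-1}$ and the $\ol_m^*$-orbit of $x_{m+1}$. Hence, modulo torsion,
\[ \Tr_{K[m+1]/K[m]}\,y_{m+1}=a_\p y_m-y_{m-1}\qquad(m\ge1)\ .\]
It follows that, for $k\subset K[m]$ and $m\ge 1$, the element
\[ \kappa_k:=\Tr_{K[m]/k}\,\alpha^{-m}(y_m-\alpha^{-1}y_{m-1})\in T_p\Sel_E(k) \]
does not depend on $m$. The \emph{Heegner class} is $\kappa_L:=(\kappa_k)_k\in\cS_L$. If $\chi$ is a character of $\Gal(k/K)$ of conductor $\p^m$ with $m\ge1$, then
\begin{equation}\label{kchi} \sum_{\sigma\in\Gal(k/K)}\chi(\sigma)\sigma\kappa_k=\alpha^{-m}y_\chi\ ,\quad\text{where}\quad y_\chi:=\sum_{\sigma\in\Gal(K[m]/K)}\chi(\sigma)\sigma y_m\ .\end{equation}

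For every character $\chi$ of $\G$ of finite order, the local signs of $L(\chi,s)$ are $-1$ exactly at the places of $\Sigma$. So $L(\chi,1)=0$. The next lemma is the function field form of a computation in \cite{CST}.

\begin{lemma}\label{GZ}
There is a constant $C\neq0$ such that, for every character $\chi$ of $\G$ of finite order and conductor $\p^m$ with $m\ge1$,
\[ \langle y_\chi,y_{\chi^{-1}}\rangle_K=C\,|\p|^m\,L'(\chi,1)\ .\]
\end{lemma}

\noindent\emph{Proof.} Put $\phi':=\eta_m\phi$. By \cite[Theorem 1.2.1]{Qi},
\[ [K[m]:K]^{-2}\langle y_\chi,y_{\chi^{-1}}\rangle_K=C_0\,L'(\chi,1)\prod_vI_v\ ,\]
\[ I_v=\frac{C_v}{L(1/2,\pi_v,\chi_v)}\int_{K_v^*/F_v^*}(t\phi'_v,\phi'_v)\,\chi_v(t)\,dt\ ,\]
where $C_0$ and the $C_v$ are nonzero and independent of $\chi$ and $m$.

If $v\neq\p$ splits in $K$, then $\chi_v$ is unramified and $\phi_v$ is a $K_v^*$-translate of the standard new vector. In the Kirillov model the integral is a constant times the product of the zeta integrals of $\phi_v$ against $\chi_v$ and $\chi_v^{-1}$. So $I_v$ is a nonzero constant. If $v\neq\p$ does not split, then $\chi_v=1$. The integral is then a volume times $(\phi_v,\phi_v)$, multiplied by $1+a_v/(|v|+1)\neq0$ if $v\notin\Sigma$ ramifies in $K$. Again $I_v$ is a nonzero constant.

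At $\p$ the $L$-factor is $1$. The matrix coefficient is a constant times $s(\mathrm{dist}(x_m,tx_m))$, where $s$ is the spherical function with $s(0)=1$. The distance is constant on each nontrivial coset of $\ol_0^*F_\p^*$, and it equals $2(m-j)$ on $\ol_j^*-\ol_{j+1}^*$ for $j<m$. Since $\chi_\p$ is trivial on $\ol_m^*$ and not on $\ol_{m-1}^*$, the integral is a constant times
\[ (1-s(2))\vol(\ol_m^*/\ol_{F_\p}^*)\ ,\qquad 1-s(2)=\frac{(|\p|+1)^2-a_\p^2}{|\p|(|\p|+1)}\neq0\ .\]
Thus $I_\p$ is proportional to $|\p|^{-m}$, while $[K[m]:K]$ is proportional to $|\p|^m$.$\qquad\square$

\medskip
We shall see in Proposition \ref{NonVan} that $L'(\chi,1)\neq0$ for some such $\chi$. Applying the lemma to the conjugates of that character shows that $C\in\Q^*$.

\begin{defin}\label{DefConst}
For $L\subset\K$ put
\[ c(L):=C\cdot q^{\,1-g_K-\deg(\Delta)/12}\prod_vc_v\ ,\]
where $v$ runs through the bad places of $K$ which split completely in $L$.
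\end{defin}

\section{A control theorem with coefficients}\label{Control}

In this section and the next we assume $j(E)\notin F^p$. Fix a finite $\tau$-stable set $S$ of places of $K$ containing those above $\p$, the bad ones, and a place where $j(E)$ reduces to a supersingular invariant. Let $U$ be the complement of $S$ in the curve of $K$.

For a finite $\wt\G$-module $N$ killed by $p^m$, let $E_N:=E[p^m]\otimes N$. This is a finite flat group scheme over $U$, with Cartier dual $E_{N^\vee}$, and $N\mapsto E_N$ is exact. Over $K$ it has a connected-\'etale sequence
\[ 0\ri E_N^0\ri E_N\ri N(\rho)\ri0\ .\]
Put $H(N):=H^1(U,E_N)$ and $V_v(N):=H^1(K_v,E_N)$ for $v\in S$. The ring $\Zp[[\wt\G]]$ acts on these groups through $N$.

\subsection{Lemmas}

\begin{lemma}\label{PT}
{\bf 1.} If $k/K$ is separable (not necessarily algebraic), then $H^0(k,E_N)=0$, $H^1(k,E_N)=(E(k^s)\otimes N)^{G_k}$, and $H(N)\ri H^1(k,E_N)$ is injective.\\
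{\bf 2.} The functors $H$ and $V_v$ are exact, and so is the sequence
\[ 0\ri H(N)\ri\bigoplus_{v\in S}V_v(N)\ri H(N^\vee)^\vee\ri0\ .\]
\end{lemma}

\noindent\emph{Proof.} Since $j(E)\notin k^p$, the group $E(k^s)$ has no $p$-torsion. The Kummer sequence gives $H^0(k^s,E_N)=0$ and $H^1(k^s,E_N)=E(k^s)\otimes N$, and we apply Hochschild--Serre. A point $P\in E(k^s)$ with $pP\in E(K^s)$ is algebraic and separable over $K$. Thus $E(k^s)/E(K^s)$ has no $p$-torsion and $H^1(K,E_N)$ injects into $H^1(k,E_N)$. Finally $H(N)$ injects into $H^1(K,E_N)$, because $U$ is normal.

By local duality (\cite[III.6.10]{Mi2}) we get $H^2(K_v,E_N)=0$. By the Poitou--Tate sequence (\cite{Ce}), $H^2(U,E_N)$ is then dual to the kernel of $H(N^\vee)\ri\bigoplus V_v(N^\vee)$, which is zero by part {\bf 1}. This proves the exactness of the functors, and the displayed sequence is what remains of the Poitou--Tate sequence.$\qquad\square$

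\medskip
We define local conditions $W_v(N)\subset V_v(N)$ by
\[ W_v(N):=\begin{cases}\Ker\{V_v(N)\ri H^1(K_v,N(\rho))\}&\text{if }v\mid\p\ ,\\ (E(K_v^{nr})\otimes N)^{G_{K_v}}&\text{if }v\nmid\p\ ,\end{cases}\]
and we put
\[ Q(N):=\bigoplus_{v\in S}V_v(N)/W_v(N)\ ,\qquad\Sel(N):=\Ker\{H(N)\ri Q(N)\}\ .\]

All error terms will be killed by powers of one element. Since inertia above $\p$ is open in $\G$, for each $v\mid\p$ there is $\gamma_v\in G_{K_v}$ with trivial image in $\G$ such that $\beta_v:=\rho(\gamma_v)$ is a positive power of $\alpha$. Let $p^c$ kill the $p$-parts of the geometric component groups of $E/K$, and put
\[ \delta:=p^c\prod_{v\mid\p}(\beta_v\gamma_v-1)(\beta_v-\gamma_v)\in\Zp[\wt\G]\ .\]
Then $\delta^\iota$ is a unit times $\delta$, and the image of $\delta$ in $\Zp[\G]$ is a nonzero constant. A family of modules is \emph{negligible} if one power of $\delta$ kills all of them. For two families of submodules we write $M\sim M'$ if $(M+M')/(M\cap M')$ is negligible.

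\begin{lemma}\label{Local}
{\bf 1.} The functor $Q$ preserves surjections and takes short exact sequences to complexes with negligible homology.\\
{\bf 2.} Let $k\subset\K K^{ar}$ be finite over $K$ and let $N_{k,m}$ be the module of maps $\Gal(k/K)\ri\Z/p^m$, so that $V_v(N_{k,m})=\bigoplus_{w\mid v}H^1(k_w,E[p^m])$. Then $W_v(N_{k,m})\sim\bigoplus_{w\mid v}E(k_w)/p^m$.\\
{\bf 3.} The subgroup $W_v(N)$ is open and $W_v(N)^\perp\sim W_v(N^\vee)$.
\end{lemma}

\noindent\emph{Proof.} Recall that the Kummer image $E(k_w)/p^m$ is open and is its own annihilator (\cite[III.7.8]{Mi2}).

{\bf Case 1:} $v\mid\p$. The groups $H^0(K_v,N(\rho))$ and $H^2(K_v,E_N^0)=H^0(K_v,N^\vee(\rho))^\vee$ are killed by $\delta$. So $V_v(N)/W_v(N)$ embeds, with negligible cokernel, in the discrete group $H^1(K_v,N(\rho))$. The latter functor is right exact, since $K_v$ has $p$-cohomological dimension one, and it is left exact up to the negligible $H^0$. This gives {\bf 1}. Since $W_v(N)$ is the image of $H^1(K_v,E_N^0)$ and $E_N^0$ is dual to $N^\vee(\rho)$, we have $W_v(N)^\perp=W_v(N^\vee)$, which gives {\bf 3}.

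Points of the formal group have Kummer classes in $W_v(N_{k,m})$. The $p$-part of $\bigoplus_wE(\mathbb{F}_w)$ is $\varinjlim_mH^0(K_v,N_{k,m}(\rho))$, so it is killed by $\delta$. Hence $\delta$ maps the Kummer image into $W_v(N_{k,m})$. Taking annihilators gives the opposite inclusion, and {\bf 2} follows.

{\bf Case 2:} $v\nmid\p$. As $E(K_v^{nr})$ has no $p$-torsion, $W_v$ is left exact, and it is right exact up to groups $H^1(K_v^{nr}/K_v,E(K_v^{nr})\otimes N)$. The subgroup $E_0(K_v^{nr})$ of points with nonsingular reduction is cohomologically trivial by Lang's theorem. So is $E_0(K_v^{nr})\otimes N$, since $N$ is a successive extension of copies of $\Z/p$. Hence these groups are killed by $p^c$. The same holds for the $p$-part of $H^1(K_v^{nr}/k_w,E(K_v^{nr}))$. This gives {\bf 1} and {\bf 2}, and shows that $W_v(N_{k,m})$ contains the Kummer image.

Now {\bf 3} holds for $N_{k,m}$ by {\bf 2}. In general, embed $N$ in a sum $N'$ of copies of some $N_{k,m}$. Then $W_v(N)$ is the inverse image of $W_v(N')$, so it is open. Up to a negligible error $W_v(N^\vee)$ is the image of $W_v(N'^\vee)$, and the annihilator of this image is the inverse image of $W_v(N'^\vee)^\perp\sim W_v(N')$. Thus $W_v(N^\vee)^\perp\sim W_v(N)$.$\qquad\square$

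\begin{lemma}\label{Rep}
Let $L\subset\K K^{ar}$ with $\Gal(L/K)$ topologically finitely generated. For finite $\L_L$-modules $N$, the group $\Hom_{\L_L}(X_L,N)$ is naturally a subgroup of $H(N)$, and $\Hom_{\L_L}(X_L,N)\sim\Sel(N)$.
\end{lemma}

\noindent\emph{Proof.} Extend our functors to discrete modules by direct limits and let $D:=\L_L^\vee$. By Shapiro's lemma, $\Sel_E(L)$ is the subgroup of $H(D)$ cut out by the Kummer conditions at $S$. So $\Sel_E(L)\sim\Sel(D)$ by Lemma \ref{Local}.

Choose an exact sequence $0\ri N\ri D^a\ri D^b$. As $H$ is left exact, $H(N)=\Hom_{\L_L}(\Hom_{\L_L}(N,D),H(D))$. By Pontrjagin duality, $\Hom_{\L_L}(X_L,N)$ is therefore the set of $x\in H(N)$ such that $\varphi_*x\in\Sel_E(L)$ for all $\varphi:N\ri D$. A fixed power of $\delta$ maps $\Sel(N)$ into this set. The converse holds because $Q(N)\ri Q(D^a)$ has negligible kernel.$\qquad\square$

\subsection{The theorem} A continuous representation $N$ of $\wt\G$ on a finite dimensional $\Qp$-vector space is \emph{admissible} if $\delta$ acts invertibly on it. For a stable lattice $N_0$ we put $H(N):=(\varprojlim_mH(N_0/p^m))\otimes\Q$, and similarly for $V_v$, $W_v$, $Q$ and $\Sel$.

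\begin{thm}\label{ControlThm}
The functors $H$ and $Q$ are exact on admissible representations. If $N$ is admissible and factors through $\Gal(L/K)$, with $L$ as in Lemma \ref{Rep}, then $\Sel(N)=\Hom_{\L_L}(X_L,N)$. If moreover $L\subset\K$, there is a functorial exact sequence
\[ 0\ri\Hom_{\L_L}(X_L,N)\ri H(N)\ri Q(N)\ri X_L\otimes_{\L_L}N\ri0\ .\]
\end{thm}

\noindent\emph{Proof.} The systems $H(N_0/p^m)$ and $Q(N_0/p^m)$ have surjective transition maps, and $\varprojlim$ and $\varprojlim^1$ of a negligible system are negligible. So the first two claims follow from the three lemmas.

For finite $N$, Lemma \ref{PT} shows that the cokernel of $H(N)\ri Q(N)$ is dual to
\[ H(N^\vee)\cap\bigoplus_vW_v(N)^\perp\ \sim\ \Sel(N^\vee)\ \sim\ \Hom_{\L_L}(X_L,N^\vee)\ .\]
The dual of the last group is $X_L^\iota\otimes N\simeq X_L\otimes N$. Apply this to $N_0/p^m$. The groups $\Hom_{\L_L}(X_L,N_0/p^m)$ are finite, so $\varprojlim^1\Sel(N_0/p^m)$ is negligible. Hence the cokernel commutes with the limit up to a negligible error.$\qquad\square$

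\subsection{The Selmer dual}\label{Dual} For $L$ a $\Zp$-finite extension put
\[ R_L:=\L_L[1/p]\ ,\qquad Y_L:=X_L[1/p]\ ,\qquad\wt Y_L:=X_{LK^{ar}}\otimes R_L[t]/(t^2)\ ,\]
where the tensor product is taken along $\gamma\mapsto\gamma|_L\,(1+t\deg\gamma)$. The ring $R_L$ is regular, factorial and Jacobson. Its maximal ideals are the kernels of the continuous characters $\chi:\Gal(L/K)\ri\Phi^*$, with $\Phi/\Qp$ finite, and those of finite order are Zariski dense.

Modules of finite length over $R_L$ or $R_L[t]/(t^2)$ are admissible. On them $\Sel$ is represented by $Y_L$ and $\wt Y_L$ respectively. A map of finitely generated modules is an isomorphism if it induces bijections on homomorphisms to all modules of finite length. Hence, for $L\subset L'$,
\begin{equation}\label{BC} Y_{L'}\otimes_{R_{L'}}R_L=Y_L\ ,\qquad\wt Y_{L'}\otimes_{R_{L'}}R_L=\wt Y_L\ ,\qquad\wt Y_L/t\wt Y_L=Y_L\ .\end{equation}

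If $X_L$ has rank one, then $\Hom_{\L_L}(X_L,\L_L)$ is reflexive of rank one, hence free. We let $u_L$ be a generator and $f_L$ a generator of $\Char_{\L_L}((X_L)_{tor})$. The matrix in the next proof is a local version of the organizing matrix of Mazur and Rubin \cite{MR}.

\begin{cor}\label{FittCor}
If $X_L$ has rank one, then $\Fitt_1(Y_L)=f_L\cdot u_L(Y_L)^2$.
\end{cor}

\noindent\emph{Proof.} We check this in the completion $\widehat R$ of $R_L$ at a maximal ideal $\m$. Put $R_n:=R_L/\m^n$. As $H$ is exact, $H(N)=H(R_n)\otimes N$ for finitely generated $R_n$-modules $N$, and $H(R_n)$ is flat, hence free over the artinian ring $R_n$. The same holds for $Q$.

By Theorem \ref{ControlThm} the kernel and the cokernel of $H(R_1)\ri Q(R_1)$ have the same finite dimension $r$. Choose bases in which this map is the sum of an identity and of the zero matrix of size $r$, and lift them compatibly for all $n$. The lifts of the identity block are invertible. Eliminating them leaves a matrix $M\in M_r(\widehat R)$ such that, functorially in $N$,
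\[ \Hom(Y_L,N)\simeq\Ker(M|N^r)\ ,\qquad Y_L\otimes N\simeq\Coker(M|N^r)\ .\]
Thus $Y_L\otimes\widehat R$ is isomorphic both to $\Coker M^t$ and to $\Coker M$.

It follows that $\Ker M=\Hom(\Coker M^t,\widehat R)$ is generated by a column vector $a$ whose entries generate $u_L(Y_L)\widehat R$. Likewise $\Ker M^t$ is generated by a column vector $b$ whose entries generate the same ideal. Since $\det M=0$, the adjugate of $M$ equals $f\,ab^t$ for some $f\in\widehat R$. Its entries generate $\Fitt_1$, so $\Fitt_1(Y_L)\widehat R=f\,u_L(Y_L)^2\widehat R$. The ideal $u_L(Y_L)$ lies in no prime of height one. Hence $f$ is the greatest common divisor of $\Fitt_1$, which is $f_L$.$\qquad\square$

\section{Universal classes}\label{Univ}

For $N$ admissible and $\psi:\G\ri\Zp$ a continuous homomorphism, let $N_\psi:=N\oplus\e N$, where $\e^2=0$, with the action twisted by $1+\e\psi$.

\begin{defin}
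A class $x\in\Sel(N)$ is \emph{universal} if it lifts to $\Sel(N_\psi)$ for every $\psi$.
\end{defin}

Fix a continuous character $\chi:\G\ri\Phi^*$ with $\Phi/\Qp$ finite. In this section $(B,\xi)$ is one of the pairs
\[ (\Phi,\chi)\ ,\qquad\big(\Phi[t]/(t^2),\ \chi\cdot(1+t\deg)\big)\ .\]
The representations $B(\xi^{\pm1})$ are admissible.

\subsection{The \'etale part} Let $K'$ be the compositum of $\K K^{ar}$ and the field cut out by $\rho$. It is abelian over $K$ and Galois over $F$. A class $x\in\Sel(B(\xi))$ has an image in $H^1(K,B(\rho\xi))$, which restricts to a homomorphism $\bar x:G_{K'}\ri B$ such that
\begin{equation}\label{conj} \bar x(g\sigma g^{-1})=\rho\xi(g)\,\bar x(\sigma)\qquad(g\in G_K)\ .\end{equation}

\begin{lemma}\label{Inj}
The map $x\mapsto\bar x$ is injective.
\end{lemma}

\noindent\emph{Proof.} Assume $\bar x=0$. The group $H^1(K'/K,B(\rho\xi))$ vanishes, because $\Gal(K'/K)$ is abelian and $\rho\xi(\gamma_v)-1$ is invertible. So $x$ has trivial image in $H^1(K,B(\rho\xi))$. After scaling, $x$ is a compatible system of classes in $\Sel(N_0/p^m)$ with trivial \'etale images.

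Take $v\in S$ where $j(E)$ has supersingular reduction. Let $k$ be the completion of a finite separable extension of $K_v^{nr}$ over which $E$ has good reduction. Over $k$ the module $N_0$ is trivial, and each coordinate of $x$ is a compatible system $z_m\in E(k)/p^m$. Triviality of the \'etale image means that $z_n$ comes from $V^nE^{(p^n)}(k)$, where $V$ is the Verschiebung. Therefore a representative of $z_m$ lies in $V^nE^{(p^n)}(k)+p^mE(k)$ for all $n\ge m$.

The points of a supersingular curve over $\overline{\mathbb{F}}_p$ form a uniquely $p$-divisible group, so here we can replace $E^{(p^n)}(k)$ by its formal group. The linear term of $V$ on formal groups is the Hasse invariant, which lies in the maximal ideal. Hence $V$ raises valuations, and the representative of $z_m$ lies in the closure of $p^mE(k)$. This subgroup is closed, by continuity of the roots of a polynomial over a complete field. So $x$ vanishes over $k$, and $x=0$ by Lemma \ref{PT}.$\qquad\square$

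\medskip
For a homomorphism $\varphi:G_{K'}\ri B$ put $\varphi^\tau(\sigma):=\rho(\tau)^{-1}\varphi(\tau\sigma\tau^{-1})$. Transport of structure gives a bijection $x\mapsto x^\tau$ from $\Sel(B(\xi))$ to $\Sel(B(\xi^\tau))$, with $\overline{x^\tau}=\bar x^\tau$. Here $\xi^\tau$ is obtained from $\xi$ by inverting $\chi$ and leaving $\deg$ unchanged.

\subsection{The theorem}

\begin{thm}\label{Rigid}
Let $x\in\Sel(B(\xi))$ be universal and let $y\in\Sel(B(\xi^{-1}))$. Then $\bar x\,\bar y=\bar x^\tau\,\bar y^\tau$ as functions on $G_{K'}$.
\end{thm}

The first two steps of the proof follow Nekov\'a\v r's description of $p$-adic heights by mixed extensions \cite{Ne}. The last one rests on the fact that a global element which is a local $p$-th power is a global one, as does the function field form of Leopoldt's conjecture (\cite{Ki}).

\medskip
\noindent\emph{Proof.} Put $N:=B(\xi)$. We regard $E_N$ as a $p$-divisible group up to isogeny with an action of $B$. The cohomology of such a group is the derived limit of that of its finite layers, tensored with $\Q$. Write $B(1)$ for $\mu_{p^\infty}\otimes B$. Then $H^1(U,B(1))=\ol(U)^*\otimes B$ and $H^1(K_v,B(1))=\widehat{K_v^*}\otimes B$, where the hat denotes $p$-adic completion. The local invariants embed $H^2(U,B(1))$ in the elements of $\bigoplus_{v\in S}B$ with sum zero.

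\subsubsection{Local heights} The class $y$ defines an extension of $B$ by $E_{B(\xi^{-1})}$ over $U$. Over $K$ its \'etale quotient is a Galois module
\[ 0\ri B(\rho\xi^{-1})\ri P\ri B\ri0\ .\]
Since $B\simeq\Hom_\Qp(B,\Qp)$ as a $B$-module, the Cartier dual of the extension defined by $y$ has the form
\[ 0\ri B(1)\ri\Y\ri E_N\ri0\ .\]
Its coboundary is, up to sign, the cup product with $y$. Over $K$, the \'etale quotient of $\Y$ is $N(\rho)$ and its connected part is $\Y^0=\Hom_B(P,B(1))$. All local invariants of $x\cup y$ vanish by Lemma \ref{Local}, so $x$ lifts to a class $\hat x\in H^1(U,\Y)$.

Let $v\mid\p$. The \'etale images of $x$ and $y$ vanish at $v$, and $H^0(K_v,B(\rho\xi^{\pm1}))=0$. Hence there is a unique $G_{K_v}$-invariant $e_v\in P$ lifting $1$, and $\hat x$ comes from a unique $z_v\in H^1(K_v,\Y^0)$. Evaluation at $e_v$ gives a splitting $\Y^0=B(1)\oplus E_N^0$ over $K_v$. Let $h_v\in\widehat{K_v^*}\otimes B$ be the first component of $z_v$, and put $h:=(h_v)_{v\mid\p}\in\widehat{K_\p^*}\otimes B$.

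\subsubsection{Reciprocity} Let $\psi:\G\ri\Zp$ be trivial on the decomposition groups at all $v\in S$ with $v\nmid\p$. We view $\psi$ as an idele class character and claim that $\psi(h)=0$.

Let $x_\psi\in\Sel(N_\psi)$ lift $x$. The twist $\Y_\psi$ of $\Y\oplus\e\Y$ by $1+\e\psi$ sits in an exact sequence
\[ 0\ri\e B(1)\ri\Y_\psi\ri\Y\times_{E_N}E_{N_\psi}\ri0\ .\]
As $E_N$ has no $H^0$, locally or globally, the $H^1$ of the fibre product is the fibre product of the $H^1$'s. So $(\hat x,x_\psi)$ has a coboundary $o\in H^2(U,B(1))$.

At $v\nmid\p$ the twist is trivial and $x_\psi=x+\e x'$ with $x'\in W_v(N)$. Thus $o_v=\pm x'\cup y=0$. At $v\mid\p$ the class $x_\psi$ comes from $H^1(K_v,E^0_{N_\psi})$. By the splitting of $\Y^0$, the pair $(\hat x-h_v,x_\psi)$ then lifts to $H^1(K_v,\Y_\psi)$. So $o_v$ is the coboundary of $(h_v,0)$, namely $\psi\cup h_v$, whose invariant is $\psi(h_v)$ up to a universal sign. The invariants of $o$ add up to zero, which proves the claim.

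Now let $\theta:K_\p^*/\ol(U)^*\ri\Zp$ be a continuous homomorphism. As $\mathrm{Pic}(U)$ is finite, a nonzero multiple of $\theta$ extends to an idele class character which is unramified on $U$ and trivial at the places $v\in S$ with $v\nmid\p$. The difference between this character and its conjugate under $\tau$ is trivial on $\A_F^*$. So it factors through $\G$, and the claim gives $\theta(h-\tau h)=0$. This holds for all $\theta$, and $\ol(U)^*$ is finitely generated. Hence $h-\tau h\in\ol(U)^*\otimes B$. Subtracting $(h-\tau h)/2$ from $\hat x$, we may assume that
\[ \tau h=h\ .\]

\subsubsection{The global Galois action} For a field $k$ put $\Omega(k):=(\varprojlim_m(k^s)^*/p^m)\otimes\Q$. Any $F$-embedding $w:K^s\ri F_\p^s$ induces an injection $\Omega(K)\ri\Omega(F_\p)$, because $F_\p/F$ is separable. Write $\Omega:=\Omega(K)\otimes B$, so that $H^1(K^s,\Y^0)=\Hom_B(P,\Omega)$.

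Let $e_0\in P$ be the image of $1\in B(\rho\xi^{-1})$. Let $z_0\in\Hom_B(P,\Omega)$ be the image of $1\in N(\rho)$ under the coboundary of the connected-\'etale sequence of $\Y$ over $K^s$. Then $q_E:=z_0(e_0)$ is the class of the connected-\'etale sequence of $E[p^\infty]$ over $K^s$, that is, the Serre--Tate parameter of $E$. It lies in $\Omega(K)$ and satisfies $gq_E=\rho(g)^2q_E$ for $g\in G_F$. It is nonzero because $E(K^s)[p]=0$.

The $\Y$-torsor $\hat x$ maps onto an $N(\rho)$-torsor $\mathcal{T}$. The fibre over a point $a\in\mathcal{T}(K^s)$ is a $\Y^0$-torsor, with a class $z(a)\in\Hom_B(P,\Omega)$. The map $a\mapsto z(a)$ is $G_K$-equivariant, and $z(a+b)=z(a)+bz_0$ for $b\in B$.

An embedding $w$ determines a decomposition group in $G_K$. This group fixes a unique point $a_w\in\mathcal{T}(K^s)$ and a unique lift $e_w\in P$ of $1$. Put
\[ h_w:=z(a_w)(e_w)\in\Omega\ .\]
By construction, $w(h_w)$ is the image of $h$ under the map $K_\p\ri F_\p^s$ induced by $w$. Let $w':=w\circ\tau^{-1}$. From $\tau h=h$ we get $w'(h_{w'})=w(h_w)$. By injectivity,
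\begin{equation}\label{global} h_{w'}=\tau h_w\quad\text{in }\Omega\ .\end{equation}

For $\sigma\in G_{K'}$ and $n\in\Z$ we have
\[ \sigma^nh_w=\big(z(a_w)+n\,\bar x(\sigma)z_0\big)\big(e_w+n\,\bar y(\sigma)e_0\big)\ .\]
Therefore $(\sigma-1)^2h_w=2\,\bar x(\sigma)\bar y(\sigma)\,q_E$, and this holds for every $w$. Applying $(\tau\sigma\tau^{-1}-1)^2$ to \eqref{global} gives
\[ 2\,\bar x(\tau\sigma\tau^{-1})\,\bar y(\tau\sigma\tau^{-1})\,q_E=2\,\bar x(\sigma)\bar y(\sigma)\,\rho(\tau)^2q_E\ .\]
Since $\Omega(K)$ is a $\Qp$-vector space and $q_E\neq0$, we can cancel $2q_E$.$\qquad\square$

\begin{cor}\label{RigidCor}
Assume $\chi^2\neq1$.
\begin{itemize}
\item[{\bf 1.}] If $\Sel(\Phi(\chi))$ contains a nonzero universal class, it has dimension one over $\Phi$.
\item[{\bf 2.}] For $B=\Phi[t]/(t^2)$, every universal class in $\Sel(B(\xi))$ maps to zero in $\Sel(\Phi(\chi))$.
\end{itemize}
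\end{cor}

\noindent\emph{Proof.} Linearly independent homomorphisms $G_{K'}\ri\Phi$ are algebraically independent. So we may read Theorem \ref{Rigid} in the symmetric algebra of $\Hom(G_{K'},\Phi)$, which is factorial.

{\bf 1.} Let $x\neq0$ be universal and $0\neq y\in\Sel(\Phi(\chi^{-1}))$. By Lemma \ref{Inj} and unique factorization, $\bar x^\tau$ is proportional to $\bar x$ or to $\bar y$. The first case is excluded by \eqref{conj}, since $\chi\neq\chi^{-1}$. So $x^\tau$ spans $\Sel(\Phi(\chi^{-1}))$, and $x$ spans $\Sel(\Phi(\chi))$.

{\bf 2.} Suppose $x$ is universal with nonzero image. Then $\bar x=x_0+tx_1$ with $x_0\neq0$. By \eqref{conj}, an element of $G_K$ of nonzero degree acts on $x_0,x_1$ by a nontrivial Jordan block, so they are independent. They lie in the generalized eigenspace for $\rho\chi$, while $x_0^\tau,x_1^\tau$ lie in the one for $\rho\chi^{-1}$. Thus all four are independent.

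Let $y$ be the image of $x^\tau$ under $t\mapsto-t$. Then $y\in\Sel(B(\xi^{-1}))$ and $\bar y=x_0^\tau-tx_1^\tau$. The image of $\tau^2$ in $\G$ is trivial, so \eqref{conj} gives $\bar y^\tau=(1-nt)(x_0-tx_1)$ with $n:=\deg(\tau^2)$. Comparing the coefficients of $t$ in $\bar x\bar y=\bar x^\tau\bar y^\tau$ we find
\[ 2\,x_0\,x_1^\tau=(2x_1+nx_0)\,x_0^\tau\ ,\]
a contradiction.$\qquad\square$

\section{The main conjecture}\label{MC}

An isogeny does not change $Y_L$, $\wt Y_L$ or the $L$-functions, and it takes Heegner classes to Heegner classes. By section \ref{EllCur}, formulas \eqref{BC} and Corollary \ref{FittCor} therefore hold for every $E$, and in sections \ref{SecNV} and \ref{SecDiv} we may go on assuming $j(E)\notin F^p$.

\subsection{Non-triviality of the Heegner class}\label{SecNV} For semistable $E$ the next lemma also follows from the $\chi$-formula of \cite{TTT}.

\begin{lemma}\label{Order}
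Let $k\subset\K$ be finite over $K$ and $\chi:\Gal(k/K)\ri\Phi^*$ a character. Let $\ell(\chi)$ be the length of $X_{kK^{ar}}\otimes\Phi[[t]]$, the tensor product being taken along $\gamma\mapsto\chi(\gamma)(1+t)^{\deg\gamma}$. Then $\ell(\chi)=\mathrm{ord}_{s=1}L(\chi,s)$.
\end{lemma}

\noindent\emph{Proof.} Let $\mathcal{E}$ be the minimal elliptic surface of $E/k$, extended to $\overline{\mathbb{F}}_p$. The space $H^2(\mathcal{E},\Qp(1))$ is finite dimensional, and it is an extension of $T_p\mathrm{Br}(\mathcal{E})\otimes\Q$ by $\mathrm{NS}(\mathcal{E})\otimes\Qp$. The eigenvalue $1$ of Frobenius has the same algebraic multiplicity on it as on $H^2(\mathcal{E},\Q_l(1))$ for $l\neq p$ (\cite[II.5]{Il}, \cite{Mi1}).

The Brauer group of $\mathcal{E}$ is the Tate--Shafarevich group of $E$ over $k\overline{\mathbb{F}}_p$. The quotient of $\mathrm{NS}(\mathcal{E})$ by the zero section and the components of fibres is the Mordell--Weil group. Removing those classes from $H^2(\mathcal{E},\Q_l(1))$ leaves the space which computes $L(E/k,s)$. Hence the eigenvalue $1$ has multiplicity $\mathrm{ord}_{s=1}L(E/k,s)$ on $T_p\Sel_E(k\overline{\mathbb{F}}_p)\otimes\Q$. The generalized eigenspace is fixed by the prime-to-$p$ group $\Gal(k\overline{\mathbb{F}}_p/kK^{ar})$, so the multiplicity on $X_{kK^{ar}}[1/p]$ is the same. This says that
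\[ \sum_{\chi'}\ell(\chi')=\sum_{\chi'}\mathrm{ord}_{s=1}L(\chi',s)\ ,\]
where $\chi'$ runs through the characters of $\Gal(k/K)$.

By Theorem \ref{ControlThm}, $\ell(\chi)$ does not depend on $k$. Characters of $p$-power order with the same kernel are conjugate over both $\Q$ and $\Qp$, so each of the two summands depends only on the kernel. We conclude by induction on the order of $\chi$.$\qquad\square$

\begin{prop}\label{NonVan}
There are a $\Zp$-finite extension $L_0$ and a ramified character $\chi$ of $\Gal(L_0/K)$, of finite order, with $L'(\chi,1)\neq0$. Consequently $\kappa_L\neq0$ for all $L\supset L_0$.
\end{prop}

\noindent\emph{Proof.} Since $L(\chi,1)=0$ for every $\chi$ of finite order, Lemma \ref{Order} and Theorem \ref{ControlThm} show that $Y_L$ has a nonzero fibre at each such character. So every $Y_L$ has positive rank. By \eqref{BC}, the $R_L$-ranks of $Y_L$ and $\wt Y_L$ cannot increase when $L$ grows. Choose $L_0$ so that both are minimal. Then choose a ramified character $\chi$ of finite order, with $\chi^2\neq1$, at which $Y_{L_0}$ and $\wt Y_{L_0}$ are locally free over $R_{L_0}$.

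For $L\supset L_0$ the fibres of $Y_L$ and $\wt Y_L$ at $\chi$ still have dimension equal to the generic rank, so these modules are locally free at $\chi$ as well. Every $\psi$ factors through some $L\supset L_0$. Hence every element of $\Sel(\Phi(\chi))=\Hom(Y_L,\Phi(\chi))$ is universal, and $Y_{L_0}$ has rank one by Corollary \ref{RigidCor}.

By Nakayama's lemma, $\wt Y_L$ is then cyclic over $R_L[t]/(t^2)$ locally at $\chi$. If its $R_L$-rank were two, it would be locally free over that ring for all $L\supset L_0$. The map sending a generator to $1\in\Phi[t]/(t^2)$ would be a universal class, against part {\bf 2} of Corollary \ref{RigidCor}. So the fibre of $\wt Y_{L_0}$ at $\chi$ has dimension one. This fibre is the reduction modulo $t^2$ of the module in Lemma \ref{Order}. Hence $\ell(\chi)=1$ and $L'(\chi,1)\neq0$. The last claim follows from Lemma \ref{GZ} and \eqref{kchi}.$\qquad\square$

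\subsection{One divisibility}\label{SecDiv} From now on we view $\kappa_L$ as a homomorphism $X_L\ri\L_L$, by \eqref{SHom}. When $X_L$ has rank one we write $\kappa_L=g_Lu_L$ with $g_L\in\L_L$.

\begin{prop}\label{Div}
If $\kappa_L\neq0$, then $X_L$ has rank one and $f_L$ divides $g_L^2$ in $R_L$.
\end{prop}

\noindent\emph{Proof.} For a character $\chi$ of $\Gal(L/K)$, the class $\chi\circ\kappa_L\in\Sel(\Phi(\chi))$ is universal. Indeed, given $\psi$, take $L'\supset L$ through which it factors and compose $\kappa_{L'}$ with $\chi(1+\e\psi)$. For $\chi$ outside a proper closed set this class is nonzero and $\chi^2\neq1$. So $X_L$ has rank one by Corollary \ref{RigidCor}, and the same applies to all $L'\supset L$.

By \eqref{BC}, $u_{L'}$ specializes to $b_{L'/L}\,u_L$ for some $b_{L'/L}\in R_L$. Fitting ideals commute with base change, so Corollary \ref{FittCor} gives, up to units of $R_L$,
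\begin{equation}\label{spec} f_L=f_{L'}|_L\cdot b_{L'/L}^2\ ,\qquad g_L=g_{L'}|_L\cdot b_{L'/L}\ ,\end{equation}
where the bar denotes the projection to $R_L$. Moreover $b_{L''/L}=b_{L''/L'}|_L\cdot b_{L'/L}$ for $L''\supset L'$.

Fix a maximal ideal $\m$ of $R_L$. By \eqref{spec} the order of vanishing of $b_{L'/L}$ at $\m$ is bounded as $L'$ varies. Choose $L'$, with Galois group of rank at least two, for which it is maximal, and let $\m'\subset R_{L'}$ be the inverse image of $\m$. Then $b_{L''/L'}\notin\m'$ for all $L''\supset L'$. Let $f^\flat$ be the product, with multiplicities, of the irreducible factors of $f_{L'}$ which do not lie in $\m'$. By \eqref{spec}, every $b_{L''/L'}$ divides $f^\flat$.

Suppose that an irreducible factor $\varphi$ of $f_{L'}$ lies in $\m'$. The prime $(\varphi)$ contains neither $f^\flat$ nor the ideal $u_{L'}(Y_{L'})$, and its zero locus has positive dimension. So there is a character $\chi$ of $\Gal(L'/K)$ with
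\[ \chi(\varphi)=0\ ,\qquad\chi(f^\flat)\neq0\ ,\qquad\chi\circ u_{L'}\neq0\ ,\qquad\chi^2\neq1\ .\]
For any $\psi$ and $L''$ large enough, the class $\chi(1+\e\psi)\circ u_{L''}$ lifts $\chi(b_{L''/L'})\,(\chi\circ u_{L'})$, and $\chi(b_{L''/L'})\neq0$. Thus $\chi\circ u_{L'}$ is universal. By Corollary \ref{RigidCor} the fibre of $Y_{L'}$ at $\chi$ has dimension one, so $\Fitt_1(Y_{L'})$ does not vanish at $\chi$. This contradicts $\chi(f_{L'})=0$.

Hence $f_{L'}\notin\m'$, and \eqref{spec} shows that $f_L$ divides $g_L^2$ in the localization at $\m$. As $\m$ was arbitrary, we are done.$\qquad\square$

\subsection{$\Zp$-extensions} We drop the assumption on $j(E)$. The comparison with the Birch and Swinnerton-Dyer formula along a tower, carried out in the next proof, is the one which led to the conjecture in \cite{PR}.

\begin{prop}\label{Line}
Let $L\subset\K$ be a $\Zp$-extension with $\kappa_L\neq0$. Then the Iwasawa invariants of $f:=f_L$ and $g:=g_L$ satisfy
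\[ 2\lambda(g)=\lambda(f)\ ,\qquad2\mu(g)=\mu(f)+\mathrm{ord}_p\,c(L)\ .\]
\end{prop}

\noindent\emph{Proof.} Write $\L:=\L_L$ and $X:=X_L$. Let $K_n$ be the $n$-th layer of $L$, $G:=\Gal(K_n/K)$ and $\kappa_n:=\kappa_{K_n}$. Put $\omega_n:=\gamma^{p^n}-1$, for a topological generator $\gamma$. Fix $n_0$ such that all characters of order greater than $p^{n_0}$ are ramified and are not zeros of $fg$. Let $\nu:=\omega_n/\omega_{n_0}$ for $n>n_0$. Below, $\chi$ runs through the characters of $G$ with $\chi(\nu)=0$ and $\p^{m(\chi)}$ is the conductor of $\chi$. We write $a\doteq b$ if $\mathrm{ord}_p(a/b)$ stays bounded as $n\ri\infty$.

Let $A_n$ be the Weil restriction of $E$ from $K_n$ to $K$. The norm $A_n\ri A_{n_0}$ is smooth and surjective. Its kernel is the abelian variety $A:=E\otimes I$, where $I:=\omega_{n_0}\Z[G]$. The dual of $A$ is $A^t=E\otimes\Z[G]/(\nu)$, and $\omega_{n_0}:A^t\ri A$ is an isomorphism. The $L$-function of $A$ is $\prod_\chi L(\chi,s)$.

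By local duality, the cokernel of $A_n(K_v)\ri A_{n_0}(K_v)$ is dual to a sum of groups $H^1(K_{n,w}/K_{n_0,w},E(K_{n,w}))$, one for each place of $K_{n_0}$ above $v$. So the proof of Lemma \ref{IntControl} gives
\begin{equation}\label{norms} \prod_v\big|\Coker\{A_n(K_v)\ri A_{n_0}(K_v)\}\big|\doteq1\ .\end{equation}

\subsubsection{The Selmer group of $A$} The group $\Sel_A(K)$ maps to the kernel of the corestriction $\Sel_E(K_n)\ri\Sel_E(K_{n_0})$. The kernel of this map is bounded by $|E(L)[p^\infty]|$ and its cokernel is bounded by \eqref{norms}. Since $\nu$ is corestriction followed by restriction, Lemma \ref{IntControl} shows that $\Sel_A(K)\ri\Sel_E(L)[\nu]=(X/\nu X)^\vee$ has bounded kernel and cokernel.

Hence $T_p\Sel_A(K)$ embeds with bounded index in $\Hom_\L(X,\L/\nu)$. This embedding takes $\Zp I\kappa_n$ to the submodule generated by $gu_L$ modulo $\nu$. The submodule generated by $u_L$ is free of rank one over $\L/\nu$. Its index is at most $|\mathrm{Ext}^1_\L(X,\L)[\nu]|$, which is bounded because $\nu$ is prime to $f$. So $\Zp I\kappa_n$ has finite index
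\begin{equation}\label{index} i_n\doteq|\L/(g,\nu)|\doteq p^{\mu(g)p^n+\lambda(g)n} \end{equation}
in $T_p\Sel_A(K)$. As $\kappa_n$ is a $\Zp$-linear combination of points, $\Sha(A/K)[p^\infty]$ is finite and $T_p\Sel_A(K)$ is $A(K)\otimes\Zp$ modulo torsion.

Finally $X/X_{tor}$ has finite index in $\L$. So the torsion subgroup of $X/\nu X$ contains $X_{tor}/\nu X_{tor}$ with bounded index, and
\begin{equation}\label{sha} |\Sha(A/K)[p^\infty]|\doteq p^{\mu(f)p^n+\lambda(f)n}\ .\end{equation}

\subsubsection{The regulator} The height pairing on $A(K)\times A^t(K)$ is induced by $\langle\ ,\ \rangle_{K_n}=p^n\langle\ ,\ \rangle_K$. Put $\Theta:=\sum_{\sigma\in G}\langle\sigma\kappa_n,\kappa_n\rangle_{K_n}\,\sigma^{-1}$. For $a\in I$ and $b\in\Z[G]/(\nu)$, the pairing of $a\kappa_n$ with $b\kappa_n$ is the coefficient of $1$ in $ab^\iota\Theta$. With $1$ in place of $\Theta$ this pairing would be perfect, so its determinant is $\pm\prod_\chi\chi(\Theta)$. By \eqref{kchi} and Lemma \ref{GZ},
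\[ \chi(\Theta)=\alpha^{-2m(\chi)}\,C\,|\p|^{m(\chi)}L'(\chi,1)\ .\]
The isomorphism $A^t\ri A$ identifies the two lattices generated by $\kappa_n$, so both have index $i_n$. Therefore all the $L'(\chi,1)$ are nonzero and
\begin{equation}\label{reg} i_n^2\,\Reg(A)\doteq C^{p^n}\prod_\chi|\p|^{m(\chi)}L'(\chi,1)\ .\end{equation}

\subsubsection{The leading term} Since $\Sha(A/K)[p^\infty]$ is finite, the main theorem of \cite{KT} says that $\Sha(A/K)$ is finite and that
\[ L_S^*(A,1)=\frac{|\Sha(A/K)|\,\Reg(A)}{|A(K)_{tor}|\,|A^t(K)_{tor}|}\,\vol(A)\ .\]
Here $L_S^*$ is the leading coefficient of the $L$-function without the Euler factors at $S$, and $\vol(A)$ is the volume of $\prod_{v\in S}A(K_v)$. It is computed with local measures on the Lie algebra which give covolume one to $\mathrm{Lie}(A)(K)$ in the adeles and mass one to the integral lattices outside $S$.

The sequence $0\ri A\ri A_n\ri A_{n_0}\ri0$ extends to abelian schemes over $U$ and is exact on their Lie algebras. So $\vol(A)\doteq\vol(A_n)/\vol(A_{n_0})$ by \eqref{norms}. Restoring the Euler factors turns $\vol(A_n)$ into $q^{e_n}\prod_wc_w$. In this expression $w$ runs through the places of $K_n$, and $e_n$ is the Euler characteristic over $\mathbb{F}_q$ of the Lie algebra of the N\'eron model of $E/K_n$.

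That N\'eron model is pulled back from $K$, because $K_n/K$ ramifies only at good places. The conductor of $\chi$, as a divisor of $K$, has norm $|\p|^{2m(\chi)}$. By Riemann--Roch and the conductor-discriminant formula,
\[ q^{e_n}\doteq q^{\,p^n(1-g_K-\deg(\Delta)/12)}\prod_\chi|\p|^{-m(\chi)}\ .\]
A bad place $v$ contributes $c_v^{p^n}$ to $\prod_wc_w$ if it splits completely in $L$, and a bounded factor otherwise. The $p$-parts of the torsion groups are bounded too. Hence
\[ C^{p^n}\prod_\chi|\p|^{m(\chi)}L'(\chi,1)\doteq c(L)^{p^n}\,|\Sha(A/K)|\,\Reg(A)\ .\]
With \eqref{reg} this gives $i_n^2\doteq c(L)^{p^n}|\Sha(A/K)|$. The proposition follows from \eqref{index} and \eqref{sha}.$\qquad\square$

\subsection{$\Zp$-finite extensions}\

\noindent\emph{Proof of Theorem \ref{ThmIntr}.} Part {\bf 1} is Proposition \ref{NonVan}. Assume $\kappa_L\neq0$. By Proposition \ref{Div} and \eqref{SHom}, the modules $X_L$ and $\cS_L$ have rank one, and
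\[ a:=\frac{g_L^2}{c(L)f_L}\in R_L\ .\]
Corollary \ref{FittCor} gives
\begin{equation}\label{ideal} \kappa_L(Y_L)^2=a\cdot\Fitt_1(Y_L)\ .\end{equation}
We show that $a$ is a unit of $\L_L$.

Given finitely many nonzero elements of $R_L$, there is a $\Zp$-extension $L_1\subset L$ such that the projection to $R_{L_1}$ preserves their $\mu$-invariants. Indeed, for $d\ge2$ a nonzero element of $\mathbb{F}_p[[\Z_p^d]]$ lies in only finitely many of the infinitely many prime ideals $(\gamma-1)$ with $\gamma$ not a $p$-th power, and we can use induction on $d$. We apply this to the following elements:
\begin{itemize}
\item $a$;
\item an element of $\Fitt_1(X_L)$ and one of $\kappa_L(X_L)$, each with minimal $\mu$-invariant (these minima are $\mu(f_L)$ and $\mu(g_L)$);
\item $\mathrm{Frob}_v-1$, for each bad place $v$ which does not split completely in $L$.
\end{itemize}
Then $\kappa_{L_1}\neq0$. The same bad places split completely in $L$ and in $L_1$, so $c(L_1)=c(L)$. Lemma \ref{IntControl}, applied to $L$ and the layers of $L_1$, shows that $X_L\otimes\L_{L_1}\ri X_{L_1}$ has finite kernel and cokernel. Hence $\mu(f_{L_1})=\mu(f_L)$ and $\mu(g_{L_1})=\mu(g_L)$, and Proposition \ref{Line} gives $\mu(a)=0$. In particular $a\in\L_L$ and $\mu(a|_{L_1})=0$.

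By \eqref{BC}, identity \eqref{ideal} specializes to $L_1$. So $a|_{L_1}$ and $g_{L_1}^2/f_{L_1}$ differ by a unit of $R_{L_1}$, and Proposition \ref{Line} gives $\lambda(a|_{L_1})=0$. Thus $a|_{L_1}$ is a unit. Since $\L_L$ is local, $a$ is a unit.

By \eqref{SHom} we have $\Char_{\L_L}(\cS_L/\L_L\kappa_L)=(g_L^\iota)$. Also $(f_L^\iota)=(f_L)$, because $X_L\simeq X_L^\iota$. This proves {\bf 2}, and \eqref{ideal} proves {\bf 3} when $\kappa_L\neq0$. For arbitrary $L$, part {\bf 3} follows by specialization from $LL_0$, using \eqref{BC}.$\qquad\square$

\medskip
\noindent\emph{Proof of Corollary \ref{CorIntr}.} Let $\m$ be the kernel of $\chi$ in $R_L$. We have $r\ge1$, since $Y_L$ has positive rank. Locally at $\m$, the module $Y_L$ has $r$ generators and relations with coefficients in $\m$. So $\Fitt_1(Y_L)$ is locally contained in $\m^{r-1}$, and it is the unit ideal there exactly when $r=1$. Now apply part {\bf 3} of Theorem \ref{ThmIntr}.$\qquad\square$

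\end{document}
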